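\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newcommand{\eps}{\varepsilon}
\newcommand{\orho}{\overline{\rho}}
\newcommand{\cT}{\mathsf{T}}
\newcommand{\cA}{\mathsf{A}}
\newcommand{\cN}{\mathsf{N}}
\newcommand{\cP}{\mathsf{P}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmAlfa}{Theorem}
\renewcommand{\thethmAlfa}{\Alph{thmAlfa}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\title[Asymptotic smoothness and non-linear quotients]{Asymptotic smoothness in Banach spaces, non-linear quotients and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the asymptotic smoothness of a super-reflexive Banach space passes, with its exact power type, to its uniform quotients and, more generally, to its coarse quotients. The proof rests on a renorming theorem for the range of a non-linear quotient map. We also obtain the corresponding statement for asymptotic convexity. We deduce that, for $1<p<\infty$, every uniform quotient of $\ell_p$ is isomorphic to a linear quotient of $\ell_p$. This settles the remaining case $p>2$ of a question asked in 1999 by Bates, Johnson, Lindenstrauss, Preiss and Schechtman.
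\end{abstract}

\maketitle

\section{Introduction}

A uniform quotient map between Banach spaces is a map which is both uniformly continuous and uniformly open (precise definitions are given in Section 2). These maps were introduced by Bates, Johnson, Lindenstrauss, Preiss and Schechtman \cite{BJLPS}, who proved a dual form of Ribe's rigidity theorem \cite{Ribe}: if $Y$ is a uniform quotient of a super-reflexive space $X$, then $Y^*$ is crudely finitely representable in $X^*$. It follows that, for $1<p<\infty$, a uniform quotient of $L_p$ is isomorphic to a linear quotient of $L_p$. They asked whether the same is true of $\ell_p$. Local arguments cannot decide this, since $\ell_p$ and $L_p$ have the same local structure. One has to understand what a non-linear quotient retains of the asymptotic structure of its domain.

\smallskip
For non-linear equivalences, the behaviour of asymptotic smoothness is well understood. Godefroy, Kalton and Lancien \cite{GKL} showed that the Szlenk power type is a uniform invariant (see also \cite{DL}). Causey, Fovelle and Lancien \cite{CFL} refined this by proving that the classes $\cA_p$ and $\cN_p$, which are defined by upper $\ell_p$ estimates on weakly null trees of finite height, are stable under coarse Lipschitz equivalences. These results rely on the Gorelik principle, which needs an approximate inverse and is not available for quotient maps.

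For uniform quotients, the known asymptotic results come from property $(\beta)$ of Rolewicz. Lima and Randrianarivony \cite{LR} used it to show that $\ell_r$ is not a uniform quotient of $\ell_p$ when $1<p<r<\infty$, and so answered the above question for $1<p<2$. Their method was developed in \cite{DKLR,DKR} and extended to coarse quotients by Zhang \cite{Zhang}. It cannot exclude that $\ell_2$ is a uniform quotient of $\ell_p$ for $p>2$, because $\ell_2$ has the better $(\beta)$-modulus. Lipschitz quotient maps from $\ell_p$ onto $\ell_r$, $r<p$, are excluded by the almost Fr\'echet differentiability theorem of \cite{JLPS}, but a uniform quotient map need not be differentiable anywhere. To our knowledge, the case $p>2$ has remained open.

\smallskip
In Section 3 we prove our main result, in which $\orho$ denotes the modulus of asymptotic uniform smoothness. It applies to coarse quotient maps, a class which contains the uniform quotient maps and the coarse Lipschitz equivalences.

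\begin{thmAlfa}\label{A}
Let $X$ be a super-reflexive Banach space and let $g: X\to Y$ be a coarse quotient map of distortion at most $L$. Then, for every $\gamma>0$, there is a norm $|\cdot|$ on $Y$ such that $\frac12\|y\|\le |y|\le 2L\|y\|$ for all $y\in Y$ and
\[
\forall \sigma\in[0,1],\qquad \orho_{|\cdot|}\Big(\frac{\sigma}{8L}\Big)\le \orho_X(\sigma)+\gamma .
\]
\end{thmAlfa}

The norm is the average over scales used in \cite{GKL}. What is new is the estimate of its modulus. We replace the Gorelik principle by a detour from a very long segment on which a real valued function almost attains its Lipschitz constant. The use of uniform smoothness along such a segment comes from \cite{BJLPS}, and that of asymptotic smoothness from \cite{JLPS}.

\smallskip
In Section 4 we combine Theorem \ref{A} with the renorming characterizations of \cite{CFL}. In the super-reflexive case, this extends the stability results recalled above from equivalences to quotients.

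\begin{thmAlfa}\label{B}
Let $1<p<\infty$, let $X$ be super-reflexive and let $Y$ be a coarse quotient of $X$. If $X$ belongs to one of the classes $\cA_p$, $\cN_p$ or $\cP_p$, then $Y$ belongs to the same class. In particular, the Szlenk power type of $Y$ is at most that of $X$.
\end{thmAlfa}

A second argument, closer in spirit to \cite{LR}, deals with asymptotic convexity.

\begin{thmAlfa}\label{C}
Let $1<p<\infty$, let $X$ be super-reflexive and let $Y$ be a coarse quotient of $X$. If $X^*\in\cA_p$, then $Y^*\in \cA_p$. Consequently, a coarse quotient of a super-reflexive asymptotic-$\ell_p$ space is asymptotic-$\ell_p$.
\end{thmAlfa}

In Section 5 we answer the question of \cite{BJLPS}. The case $p>2$ of the next statement is the new one.

\begin{thmAlfa}\label{D}
Let $1<p<\infty$. A Banach space is a uniform quotient of $\ell_p$, or a coarse quotient of $\ell_p$, if and only if it is isomorphic to a linear quotient of $\ell_p$.
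\end{thmAlfa}

We end that section with a few related problems.

\section{The properties and the maps}

All Banach spaces are real and non-zero. We write $B_X$ and $S_X$ for the closed unit ball and the unit sphere of $X$. A norm $|\cdot|$ on $X$ is \emph{$M$-equivalent} if $M^{-1}\|x\|\le|x|\le M\|x\|$ for all $x\in X$. Throughout, $1<p<\infty$ and $q$ is the exponent conjugate to $p$.

\subsection{Asymptotic smoothness}
For $\sigma\ge0$, put
\[
\orho_X(\sigma)=\sup\ \limsup_\alpha\|x+\sigma x_\alpha\|-1,
\]
the supremum being taken over all $x\in B_X$ and all weakly null nets $(x_\alpha)$ in $B_X$. This function is non-decreasing and $0\le\orho_X(\sigma)\le\sigma$. Let $v\in B_X$, $t>0$ and $c\ge0$. If $(w_\alpha)$ is weakly null and $\|w_\alpha\|\le\sigma t+c$, then the definition and the triangle inequality give
\begin{equation}\label{aus}
\limsup_\alpha\|tv+w_\alpha\|\le t\big(1+\orho_X(\sigma)\big)+c .
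\end{equation}

The classes we consider are defined by a game. At move $i$, Player I names a weak neighborhood $U_i$ of $0$ and Player II answers with a vector $x_i\in U_i\cap B_X$. The space $X$ belongs to $\cA_p$ if there is $c>0$ such that, for each $n$, Player I can force
\[
\forall a\in\mathbb R^n,\qquad \Big\|\sum_{i=1}^na_ix_i\Big\|\le c\|a\|_p .
\]
The class $\cN_p$ is obtained by asking only for $\|\sum_{i=1}^n x_i\|\le cn^{1/p}$. The class $\cT_p$ is obtained by asking for an upper $\ell_p$ estimate in the game of infinite length. Finally, $\cP_p=\bigcap_{1<r<p}\cT_r$. A reflexive space $X$ is \emph{asymptotic-$\ell_p$} if $X\in\cA_p$ and $X^*\in \cA_q$. By duality, this is the usual notion of \cite{MMT}.

For a weak$^*$-compact set $D\subset X^*$ and $\eps>0$, the Szlenk derivative $s_\eps(D)$ consists of the points of $D$ all of whose relative weak$^*$-neighborhoods have diameter at least $\eps$. We say that $X$ has \emph{$q$-summable Szlenk index} if the sums $\sum_{i=1}^n\eps_i^q$ are bounded over all finite sequences such that $s_{\eps_1}\cdots s_{\eps_n}(B_{X^*})\neq\varnothing$. We shall use the following results from \cite[Section 3]{CFL}.

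\begin{theorem}\label{char}
Let $X$ be a Banach space.
\begin{enumerate}[(i)]
\item $X\in\cA_p$ if and only if $X$ has $q$-summable Szlenk index. This is also equivalent to the existence of $M,C\ge1$ such that, for each $\tau\in(0,1]$, some $M$-equivalent norm satisfies $\orho_{|\cdot|}(\sigma)\le C\sigma^p$ for all $\sigma\ge\tau$.
\item $X\in\cN_p$ if and only if there are $M,C\ge1$ such that, for each $\sigma\in(0,1]$, some $M$-equivalent norm satisfies $\orho_{|\cdot|}(\sigma)\le C\sigma^p$.
\item $X\in \cT_p$ if and only if some equivalent norm satisfies $\sup_{\sigma>0}\orho_{|\cdot|}(\sigma)/\sigma^p<\infty$.
\item $\cT_p\subset\cA_p\subset\cN_p\subset\cP_p$, and $X\in\cP_p$ if and only if the Szlenk power type of $X$ is at most $q$.
\end{enumerate}
\end{theorem}

By Pisier's theorem \cite{Pisier}, a super-reflexive space has an equivalent norm which is uniformly smooth of power type. It therefore belongs to $\cT_r$ for some $r>1$.

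\subsection{Non-linear quotients}
A map $g:X\to Y$ is a \emph{uniform quotient map} if it is uniformly continuous and, for every $r>0$, there is $\delta>0$ such that $g(x)+\delta B_Y\subset g(x+rB_X)$ for all $x\in X$.

\begin{definition}\label{cq}
A map $g:X\to Y$ is a \emph{coarse quotient map} if there are $a,b,K>0$ with the following properties.
\begin{enumerate}[(Q1)]
\item $\|g(x)-g(x')\|\le a\|x-x'\|+K$ for all $x,x'\in X$.
\item For all $x\in X$ and $y\in Y$, there is $h\in X$ such that
\[
\|h\|\le b\|y\|+K\quad\text{and}\quad\|g(x+h)-g(x)-y\|\le K .
\]
\end{enumerate}
We say that $g$ has \emph{distortion at most $L$}, where $L\ge1$, if one can take $ab\le L$.
\end{definition}

Cutting segments into pieces of bounded length shows that this is equivalent, for Banach spaces, to the definition given in \cite{Zhang}. It also shows that uniform quotient maps are coarse quotient maps. After dividing $g$ by $a$ and enlarging $K$, we may assume that $a=1$ and $b=L$. We then say that $g$ is \emph{normalized}. A vector $h$ as in (Q2) will be called a \emph{lift of $y$ at $x$}.

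The next theorem is proved in \cite{BJLPS} for uniform quotients and in \cite{Zhang} for coarse quotients.

\begin{theorem}\label{local}
If $Y$ is a coarse quotient of a super-reflexive space $X$, then $Y^*$ is crudely finitely representable in $X^*$. In particular, $Y$ is super-reflexive.
\end{theorem}

\section{The renorming theorem}

In this section, $g:X\to Y$ is a normalized coarse quotient map with constants $L$ and $K$. Following \cite{GKL}, we define, for $R\ge K$ and $y^*\in Y^*$,
\[
|y^*|_R=\sup\Big\{\frac{y^*\big(g(x)-g(x')\big)}{\|x-x'\|}:\ \|x-x'\|\ge R\Big\}.
\]

\begin{lemma}\label{norms}
Each $|\cdot|_R$ is a weak$^*$ lower semi-continuous norm on $Y^*$. It is non-increasing in $R$, and $L^{-1}\|y^*\|\le|y^*|_R\le2\|y^*\|$.
\end{lemma}

\begin{proof}
The upper estimate follows from (Q1). For the lower one, let $y\in S_Y$ with $y^*(y)>0$, and let $h$ be a lift of $sy$ at $0$. By (Q1), $\|h\|\ge s-2K$. So, for $s$ large enough,
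\[
|y^*|_R\ge \frac{sy^*(y)-K\|y^*\|}{Ls+K},
\]
and we let $s$ tend to $\infty$. The other assertions are clear.
\end{proof}

We now come to the key estimate. Let us first describe the difficulty. The lifts $h_\alpha$ of a net of vectors of $Y$ have a weak limit $h$, which may be as large as the lifts themselves. Asymptotic smoothness controls $h_\alpha-h$, but says nothing about $h$. However, in a uniformly smooth space, a detour by $h$ costs almost nothing if it is spread over a long enough segment.

\begin{lemma}\label{key}
Assume that the norm of $X$ is uniformly smooth and let $\gamma\in(0,1)$. There exists $\Lambda\ge3$ such that, for all $R\ge K/\gamma$, all $\sigma\in[0,1]$, all $y^*\in B_{Y^*}$ and all weak$^*$-null nets $(y^*_\alpha)$ in $B_{Y^*}$,
\begin{align*}
\big(1+\orho_X(\sigma)\big)\liminf_\alpha|y^*+y^*_\alpha|_R\ \ge\ & |y^*|_R+\frac{\sigma}{2L}\liminf_\alpha\|y^*_\alpha\|\\
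&-2\Lambda\big(|y^*|_R-|y^*|_{4\Lambda R}\big)-10\gamma .
\end{align*}
\end{lemma}

\begin{proof}
By uniform smoothness, we can choose $\Lambda\ge3$ so that $\|sv+w\|+\|sv-w\|\le 2s+\gamma$ whenever $v\in S_X$, $w\in B_X$ and $s\ge\Lambda-1$. If $v^*\in S_{X^*}$ satisfies $v^*(v)=1$, then $\|sv-w\|\ge s-v^*(w)$, and therefore
\begin{equation}\label{us}
\|sv+w\|\le s+v^*(w)+\gamma .
\end{equation}

Passing to a subnet, we may assume that $|y^*+y^*_\alpha|_R$ converges to its lower limit $\ell$ and that $\|y^*_\alpha\|$ converges to some $\eps$. It is enough to prove the inequality with $\eps$ in place of $\liminf_\alpha\|y^*_\alpha\|$. Set
\[
\varphi=y^*\circ g,\qquad A=|y^*|_R,\qquad B=|y^*|_{4\Lambda R}.
\]
By Lemma \ref{norms}, $A\le2$ and $\ell\le4$. By the definition of $B$, there are $z\in X$, $v\in S_X$ and $t\ge 2R$ such that the points $x_\pm=z\pm\Lambda tv$ satisfy
\begin{equation}\label{extremal}
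\varphi(x_+)-\varphi(x_-)\ge 2\Lambda tB-\gamma t .
\end{equation}
Note that $K\le\gamma t/2$. Let $v^*\in S_{X^*}$ satisfy $v^*(v)=1$.

Pick $y_\alpha\in B_Y$ with $y^*_\alpha(y_\alpha)\ge\|y^*_\alpha\|-\gamma$, and let $h_\alpha$ be a lift of $\frac{\sigma t}{2L}y_\alpha$ at $z$. Then
\[
\|h_\alpha\|\le\frac{\sigma t}{2}+K\le t .
\]
Since $X$ is reflexive, we may pass to a further subnet and assume that $(h_\alpha)$ converges weakly to some $h$, which obeys the same bound. Put
\[
u=z+h-tv\qquad\text{and}\qquad u_\alpha=z+h_\alpha .
\]
We shall estimate $|y^*+y^*_\alpha|_R$ by testing it on the pair $u,u_\alpha$.

\smallskip
\emph{The distance from $u$ to $u_\alpha$.} We have $u_\alpha-u=tv+(h_\alpha-h)$, where $(h_\alpha-h)$ is weakly null and bounded by $\sigma t+2K$. By \eqref{aus},
\begin{equation}\label{e1}
\limsup_\alpha\|u_\alpha-u\|\le t\big(1+\orho_X(\sigma)+\gamma\big).
\end{equation}
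Moreover $v^*(u_\alpha-u)\to t\ge2R$, so that eventually $\|u_\alpha-u\|\ge R$.

\smallskip
\emph{The increment of $y^*\circ g$.} Consider the path $x_-,u,u_\alpha,x_+$. Its two outer edges are
\[
u-x_-=(\Lambda-1)tv+h\qquad\text{and}\qquad x_+-u_\alpha=\Lambda tv-h_\alpha .
\]
Each has length at least $(\Lambda-2)t\ge R$. By \eqref{us}, the sum of their lengths is at most
\[
(2\Lambda-1)t+v^*(h-h_\alpha)+2\gamma t,
\]
and $v^*(h-h_\alpha)\to0$. Along each of these two edges, $\varphi$ increases by at most $A$ times the length. Comparing with \eqref{extremal}, we get
\begin{align}
\liminf_\alpha\big(\varphi(u_\alpha)-\varphi(u)\big)&\ge 2\Lambda tB-\gamma t-A\big((2\Lambda-1)t+2\gamma t\big)\notag\\
&\ge t\big(A-2\Lambda(A-B)-5\gamma\big).\label{e2}
\end{align}

\smallskip
\emph{The increment of $y^*_\alpha\circ g$.} The vector $g(z)-g(u)$ does not depend on $\alpha$, so $y^*_\alpha(g(z)-g(u))\to0$. By the choice of $h_\alpha$,
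\[
y^*_\alpha\big(g(u_\alpha)-g(z)\big)\ge\frac{\sigma t}{2L}\big(\|y^*_\alpha\|-\gamma\big)-K .
\]
Hence
\begin{equation}\label{e3}
\liminf_\alpha\, y^*_\alpha\big(g(u_\alpha)-g(u)\big)\ge t\Big(\frac{\sigma\eps}{2L}-\gamma\Big).
\end{equation}

\smallskip
Eventually, we have
\[
(y^*+y^*_\alpha)\big(g(u_\alpha)-g(u)\big)\le|y^*+y^*_\alpha|_R\,\|u_\alpha-u\| .
\]
So \eqref{e1}, \eqref{e2} and \eqref{e3} yield
\[
\ell\big(1+\orho_X(\sigma)+\gamma\big)\ge A+\frac{\sigma\eps}{2L}-2\Lambda(A-B)-6\gamma .
\]
Since $\ell\le4$, this finishes the proof.
\end{proof}

The constant $\Lambda$ is large, but it multiplies a telescoping term. We can therefore remove it by averaging over the scales.

\begin{proof}[Proof of Theorem \ref{A}]
We may assume that $g$ is normalized and that $\gamma\in(0,1)$.

Suppose first that the norm of $X$ is uniformly smooth, and let $\Lambda$ be given by Lemma \ref{key}. Set $R_k=(4\Lambda)^kK/\gamma$, fix an integer $N\ge4\Lambda/\gamma$, and define
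\[
|y^*|=\frac1N\sum_{k=0}^{N-1}|y^*|_{R_k}.
\]
By Lemma \ref{norms}, we have $L^{-1}\|y^*\|\le|y^*|\le2\|y^*\|$, and this is the dual of a norm $|\cdot|$ on $Y$ satisfying $\frac12\|y\|\le|y|\le L\|y\|$. For $y^*\in B_{Y^*}$,
\[
\frac{2\Lambda}{N}\sum_{k=0}^{N-1}\big(|y^*|_{R_k}-|y^*|_{R_{k+1}}\big)\le\frac{4\Lambda}{N}\le\gamma .
\]
We average the inequalities of Lemma \ref{key} for $R=R_0,\dots,R_{N-1}$ and use homogeneity. For all $\sigma\in[0,1]$, all $y^*\in 2LB_{Y^*}$ and all weak$^*$-null nets $(y^*_\alpha)$ in $2LB_{Y^*}$, we obtain
\begin{equation}\label{dual}
\big(1+\orho_X(\sigma)\big)\liminf_\alpha|y^*+y^*_\alpha|\ge|y^*|+\frac{\sigma}{2L}\liminf_\alpha\|y^*_\alpha\|-22L\gamma .
\end{equation}

Now let $|y|\le1$, let $(y_\alpha)$ be weakly null with $|y_\alpha|\le1$, and put $s=\sigma/4L$. Choose $u^*_\alpha\in Y^*$ such that $|u^*_\alpha|=1$ and $u^*_\alpha(y+sy_\alpha)=|y+sy_\alpha|$. Passing to a subnet, we may assume that $|y+sy_\alpha|$ converges to its upper limit, that $(u^*_\alpha)$ is weak$^*$-convergent to some $y^*$, and that the norms of the functionals $y^*_\alpha=u^*_\alpha-y^*$ converge. Note that $\|y^*\|\le L$ and $\|y^*_\alpha\|\le2L$. Since $u^*_\alpha(y)\to y^*(y)$ and $y^*(y_\alpha)\to0$, it follows from \eqref{dual} that
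\begin{align*}
\lim_\alpha|y+sy_\alpha|&=y^*(y)+s\lim_\alpha y^*_\alpha(y_\alpha)\\
&\le|y^*|+\frac{\sigma}{2L}\lim_\alpha\|y^*_\alpha\|\le1+\orho_X(\sigma)+22L\gamma .
\end{align*}
We have proved that
\begin{equation}\label{smoothcase}
\forall\sigma\in[0,1],\qquad\orho_{|\cdot|}\Big(\frac{\sigma}{4L}\Big)\le\orho_X(\sigma)+22L\gamma .
\end{equation}

We turn to the general case. Let $\|\cdot\|_0$ be an equivalent uniformly convex norm on $X^*$. For every $\delta>0$, the norm $(\|\cdot\|^2+\delta\|\cdot\|_0^2)^{1/2}$ on $X^*$ is uniformly convex. Taking $\delta$ small, passing to the predual and rescaling, we get a uniformly smooth norm $\|\cdot\|'$ on $X$ such that $\|x\|\le\|x\|'\le(1+\gamma)\|x\|$. For $\sigma\in[0,1]$,
\[
\orho_{\|\cdot\|'}(\sigma)\le(1+\gamma)\big(1+\orho_X(\sigma)\big)-1\le\orho_X(\sigma)+2\gamma .
\]
For this new norm, $g$ is normalized with constants $2L$ and $2K$. The first part of the proof provides a norm on $Y$ such that $\frac12\|y\|\le|y|\le2L\|y\|$ and, by \eqref{smoothcase},
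\[
\orho_{|\cdot|}\Big(\frac{\sigma}{8L}\Big)\le\orho_X(\sigma)+(44L+2)\gamma .
\]
Since $\gamma$ was arbitrary, we are done.
\end{proof}

\section{Non-linear stabilities}

If $g:X\to Y$ has distortion at most $L_0$, then it has distortion at most $M^2L_0$ for any $M$-equivalent norm on $X$. This allows us to combine the previous section with Theorem \ref{char}.

\subsection{Asymptotic smoothness}

\begin{proof}[Proof of Theorem \ref{B}]
Let $g:X\to Y$ be a coarse quotient map of distortion at most $L_0$. Assume that $X\in\cA_p$, let $M$ and $C$ be as in Theorem \ref{char}(i), and put $L=M^2L_0$. Fix $\tau\in(0,1]$ and equip $X$ with an $M$-equivalent norm whose modulus is at most $C\sigma^p$ for $\sigma\ge\tau$. Theorem \ref{A}, applied with $\gamma=\tau^p$, gives a $2L$-equivalent norm on $Y$ such that
\[
\orho_{|\cdot|}(s)\le C(8Ls)^p+\tau^p\le\big(C(8L)^p+1\big)s^p\qquad\text{whenever }\tau\le s\le\frac1{8L}.
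\]
For $s\ge1/8L$, we have $\orho_{|\cdot|}(s)\le s\le(8L)^{p-1}s^p$. None of these constants depends on $\tau$, so $Y\in\cA_p$.

Assume now that $X\in\cN_p$, with constants $M$ and $C$ as in Theorem \ref{char}(ii). Given $0<s\le1/8L$, we use the norm on $X$ associated with $\sigma=8Ls$ and we take $\gamma=s^p$. The same computation shows that $Y\in\cN_p$.

Finally, Theorem \ref{char}(iv) implies that $\cP_p=\bigcap_{1<r<p}\cA_r$. The last two assertions follow.
\end{proof}

\subsection{Asymptotic convexity}

Let $X$ be super-reflexive and let $g:X\to Y$ be normalized, with constants $L$ and $K$. By Theorem \ref{local}, $Y$ is super-reflexive. We identify it with $Y^{**}$, so that the Szlenk derivation acts on the weakly compact subsets of $Y$.

For $R>0$ and $\lambda\in\mathbb R$, let $E(R,\lambda)$ be the set of those $y\in B_Y$ such that, for every $x\in X$, there is $h\in X$ with
\[
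\|h\|\le\lambda R\qquad\text{and}\qquad\|g(x+h)-g(x)-Ry\|\le K .
\]
This set increases with $\lambda$ and is empty for $\lambda<0$. By (Q2), $E(R,2L)=B_Y$ when $R\ge K$. The next lemma says that a weak limit is cheaper to lift than its approximants, provided we pass to a larger scale.

\begin{lemma}\label{convex}
For every $\gamma>0$, there exist $N\in\mathbb N$ and $R_0\ge K$ with the following property. Let $R\ge R_0$, $\lambda\le3L$, $\eps>0$ and $\sigma\in(0,1]$. If $y$ is the weak limit of a net $(y_\alpha)$ in $E(R,\lambda)$ such that $\|y_\alpha-y\|\ge\eps$ for all $\alpha$, then $y\in E(NR,\mu+\gamma)$, where
\[
\mu=\lambda+3L\,\orho_{X^*}(\sigma)-\frac{\sigma\eps}{4}.
\]
\end{lemma}

\begin{proof}
Put $\eta=\gamma/11L$ and $R_0=\max\{K,K/\eta\}$. The space $Z=X\oplus_\infty Y$ is super-reflexive, so it belongs to $\cN_r$ for some $r>1$. Hence there is $N$ such that Player I can force $\|\sum_{l=1}^Nw_l\|\le\eta N$ in the game on $Z$. We fix such a strategy.

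Let $x\in X$. For each $\alpha$, pick $h_\alpha$ such that
\[
\|h_\alpha\|\le\lambda R\qquad\text{and}\qquad\|g(x+h_\alpha)-g(x)-Ry_\alpha\|\le K .
\]
Pass to a subnet along which $(h_\alpha)$ converges weakly to some $h$ and $\|h_\alpha-h\|$ converges to some $d$. We claim that
\begin{equation}\label{drift}
\|h\|\le\mu R+K .
\end{equation}
Indeed, set $w=g(x+h)-g(x)$. By (Q1), $\|Ry_\alpha-w\|\le\|h_\alpha-h\|+2K$, and so $\|Ry-w\|\le d+2K$ by weak lower semi-continuity. It follows that $R\eps\le2d+4K$. Next, choose $x^*\in S_{X^*}$ norming $h$ and $z^*_\alpha\in S_{X^*}$ norming $h_\alpha-h$. We may assume that $(z^*_\alpha)$ converges weakly to some $z^*$. Then the functionals $x^*_\alpha=\frac12(z^*_\alpha-z^*)$ form a weakly null net in $B_{X^*}$, and $(x^*+\sigma x^*_\alpha)(h_\alpha)\to\|h\|+\sigma d/2$. Therefore
\[
\|h\|+\frac{\sigma d}{2}\le\lambda R\big(1+\orho_{X^*}(\sigma)\big).
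\]
Since $d\ge R\eps/2-2K$ and $\lambda\le3L$, this proves \eqref{drift}. Observe also that the vectors
\[
w_\alpha=\Big(\frac{h_\alpha-h}{6LR},\frac{y_\alpha-y}{2}\Big)
\]
form a weakly null net in $B_Z$.

Now fix $x_0\in X$. We define $x_1,\dots,x_N$ recursively. Given $x_{l-1}$, we carry out the above construction at $x=x_{l-1}$ and choose $\alpha$ so that $w_\alpha$ lies in the neighborhood named by Player I at move $l$. Player II plays this vector, and we put $x_l=x_{l-1}+h_\alpha$. Using \eqref{drift} and the outcome of the game, we get
\begin{gather*}
\|x_N-x_0\|\le N(\mu R+K)+6L\eta NR,\\
\|g(x_N)-g(x_0)-NRy\|\le NK+2\eta NR\le3\eta NR .
\end{gather*}
Let $h'$ be a lift of $g(x_0)+NRy-g(x_N)$ at $x_N$. Then $\|g(x_N+h')-g(x_0)-NRy\|\le K$ and
\[
\|x_N+h'-x_0\|\le NR\,(\mu+\eta+6L\eta+3L\eta+\eta)\le NR\,(\mu+\gamma).
\]
As $x_0$ was arbitrary, $y\in E(NR,\mu+\gamma)$.
\end{proof}

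\begin{proof}[Proof of Theorem \ref{C}]
Let $g:X\to Y$ have distortion at most $L_0$. Let $M$ and $C$ be the constants given by Theorem \ref{char}(i) for $X^*$, and put $L=M^2L_0$. Choose $c\in(0,2^{1-q}]$ such that $72LCc^{p-1}\le1$.

Suppose that $\eps_1,\dots,\eps_n>0$ and that $s_{\eps_n}\cdots s_{\eps_1}(B_Y)\neq\varnothing$. Then $\eps_i\le2$, so $\sigma_i=c\,\eps_i^{q-1}$ belongs to $(0,1]$. Since $X$ is reflexive, we can equip it with an $M$-equivalent norm such that $\orho_{X^*}(\sigma_i)\le C\sigma_i^p$ for all $i$. We then normalize $g$ for this norm. Note that
\[
3L\,\orho_{X^*}(\sigma_i)-\frac{\sigma_i\eps_i}{12}\le\Big(3LCc^p-\frac{c}{12}\Big)\eps_i^q\le-\frac{c}{24}\eps_i^q .
\]
Let $N$ and $R_0$ be given by Lemma \ref{convex} for $\gamma=1/n$, and set
\[
\lambda_j=2L+\frac jn-\frac{c}{24}\sum_{i=1}^j\eps_i^q\le3L\qquad(0\le j\le n).
\]
Every point $y$ of a set $s_\eps(D)$ is the weak limit of a net in $D$ which stays at distance at least $\eps/3$ from $y$. Starting from $B_Y=E(R_0,\lambda_0)$, we deduce by induction from Lemma \ref{convex} that
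\[
s_{\eps_j}\cdots s_{\eps_1}(B_Y)\subset E(N^jR_0,\lambda_j)\qquad(1\le j\le n).
\]
For $j=n$ this set is not empty. So $\lambda_n\ge0$, and $\sum_{i=1}^n\eps_i^q\le72L/c$. We have shown that $Y^*$ has $q$-summable Szlenk index, which means that $Y^*\in\cA_p$.

The statement on asymptotic-$\ell_p$ spaces follows from Theorem \ref{B} and from the first assertion, applied with $q$ in place of $p$.
\end{proof}

\section{Quotients of $\ell_p$}

We shall need two classical results from the linear theory. The first is due to Johnson and Odell \cite{JO} and the second to Johnson \cite{J}.

\begin{theorem}\label{linear}
Let $2<r<\infty$.
\begin{enumerate}[(i)]
\item A subspace of $L_r$ which contains no isomorphic copy of $\ell_2$ is isomorphic to a subspace of $\ell_r$.
\item Let $Y$ be isomorphic to a quotient of $L_r$. Assume that there is $\lambda>0$ such that every normalized weakly null sequence in $Y$ has a subsequence $(y_i)$ with $\|\sum_{i=1}^ny_i\|\le\lambda n^{1/r}$ for all $n$. Then $Y$ is isomorphic to a quotient of $\ell_r$.
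\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{D}]
A bounded linear surjection is a uniform quotient map, and hence a coarse quotient map. Conversely, let $Y$ be a coarse quotient of $\ell_p$. We may assume that it is infinite-dimensional. By (Q1) and (Q2), every point of $Y$ lies within a fixed distance of a countable set, so $Y$ is separable. By Theorem \ref{local}, $Y$ is reflexive and $Y^*$ is crudely finitely representable in $\ell_q$. Therefore $Y^*$ is isomorphic to a subspace of $L_q$ (see \cite{LP}), and $Y$ is isomorphic to a quotient of $L_p$. This settles the case $p=2$.

Assume that $p>2$. Since $\ell_p\in\cA_p$, Theorem \ref{B} gives $Y\in\cA_p$, say with constant $c$. Consider a normalized weakly null sequence in $Y$. We play successively the games of lengths $1,2,4,\dots$, with Player I following a winning strategy and Player II always answering with a later term of the sequence. This produces a subsequence $(y_i)$, split into consecutive blocks of lengths $2^j$, $j\ge0$, such that all the partial sums of the $j$-th block have norm at most $c2^{j/p}$. Hence, for every $n$,
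\[
\Big\|\sum_{i=1}^ny_i\Big\|\le c\sum_{j\ge0,\ 2^j\le n}2^{j/p}\le\frac{c}{1-2^{-1/p}}\,n^{1/p}.
\]
By Theorem \ref{linear}(ii), $Y$ is isomorphic to a quotient of $\ell_p$.

For $p<2$, the result is known \cite{LR,Zhang}, and it also follows from Theorem \ref{C}. Indeed, $Y^*\in\cA_q$ with $q>2$, so $Y^*$ contains no copy of $\ell_2$. By Theorem \ref{linear}(i), $Y^*$ embeds into $\ell_q$, and we conclude by duality.
\end{proof}

\begin{corollary}
Let $1<p,r<\infty$. Then $\ell_r$ is a uniform or coarse quotient of $\ell_p$ if and only if $r=p$. If $p\neq2$, then $L_p$ is not a coarse quotient of $\ell_p$.
\end{corollary}

\begin{proof}
By Theorem \ref{C}, a coarse quotient of $\ell_p$ is asymptotic-$\ell_p$, and $\ell_r$ has this property only for $r=p$. For the last assertion, recall that $\ell_2$ is a linear quotient of $L_p$.
\end{proof}

The proof of Lemma \ref{key} uses uniform smoothness to absorb the weak limit of the lifts. We do not know whether an asymptotic assumption would be enough.

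\begin{problem}
Does Theorem \ref{B} remain true if $X$ is only assumed to have property $(\beta)$? In particular, can $\ell_2$ be a uniform quotient of $\big(\sum_{n=1}^\infty\ell_1^n\big)_{\ell_p}$ for some $p>2$?
\end{problem}

Kalton \cite{Kalton} showed that, for general Banach spaces, the class $\cT_p$ is not stable even under uniform homeomorphisms. Because of the error term $\gamma$, Theorem \ref{A} does not decide the super-reflexive case.

\begin{problem}
Let $X\in\cT_p$ be super-reflexive. Does every uniform quotient of $X$ belong to $\cT_p$?
\end{problem}

\end{document}
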